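\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title{Intersections of quadrics with a prescribed rationality criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14E08. Secondary: 14G05, 14G12, 14M10.}

\begin{document}

\begin{abstract}
For every projective variety \(Z\) over a field \(k\) of characteristic \(0\), we construct a smooth complete intersection of quadrics over \(k(t)\) that has a rational point and that becomes rational over \(L(t)\) exactly when \(Z\) has an \(L\)-point. As an application, we obtain intersections of quadrics over \(\mathbb C(s)\) that are rational at every place and universally \(\mathrm{CH}_0\)-trivial, yet not retract rational.
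\end{abstract}

\maketitle

\section{Introduction}

Let \(Z\) be a projective variety over a field \(k\). Is there a smooth projective variety \(X\) that becomes rational over precisely those extensions of \(k\) in which \(Z\) has a point?

If \(Z\) is a smooth quadric of positive dimension or a Severi--Brauer variety, one can take \(X=Z\). The question is harder if \(X\) is required to have a rational point. The model case is a smooth intersection of two quadrics \(X\subset\P^5\). By work of Hassett--Tschinkel \cite{HT} and Benoist--Wittenberg \cite{BW}, such a threefold is rational if and only if its variety of lines has a point. That variety is a torsor under the Jacobian of a genus \(2\) curve \cite{Wang}. Kuznetsov--Prokhorov \cite{KP} proved similar criteria for other Fano threefolds, with conics or twisted cubics in place of lines. These criteria rest on the intermediate Jacobian, so the varieties \(Z\) that occur in them are very special.

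We show that, once a single variable is adjoined to the ground field, \emph{every} \(Z\) occurs, and that intersections of quadrics suffice.

\begin{theorem}\label{thm:main}
Let \(k\) be a field of characteristic \(0\), and let \(Z\) be a projective \(k\)-scheme. There are integers \(r,N\) and a smooth complete intersection \(X\subset\P^N_{k(t)}\) of \(r\) quadrics, with \(X(k(t))\neq\emptyset\), such that the following are equivalent for every field extension \(L/k\):
\begin{enumerate}
\item[(a)] \(Z(L)\neq\emptyset\).
\item[(b)] \(X\) contains an \((r-1)\)-plane defined over \(L(t)\).
\item[(c)] \(X\) is rational over \(L(t)\).
\item[(d)] \(X\) is retract rational over \(L((t^{1/e}))\) for some \(e\geq 1\).
\end{enumerate}
Moreover, \(X\) is rational over every extension of \(k(t)\) in which \(Z\) has a point.
\end{theorem}

Stable rationality over \(L(t)\) lies between (c) and (d), so it is also equivalent to (a). The projectivity hypothesis cannot simply be dropped. Remark~\ref{rem:converse} determines exactly which schemes of finite type occur.

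The theorem has content already for finite \(Z\). Let \(M/k\) be a finite Galois extension with group \(G\), and let \(\mathcal F\) be any set of subgroups of \(G\) closed under conjugation and under passing to subgroups. Taking \(Z=\coprod_{H\in\mathcal F}\Spec M^H\) gives an \(X\) that is rational over \(M^H(t)\) if and only if \(H\in\mathcal F\).

A criterion of this kind turns a failure of the Hasse principle for \(Z\) into a failure of the local-to-global principle for rationality. Frei--Ji \cite{FJ} applied the criterion for two quadrics in this way to obtain a threefold over \(\Q\) that is irrational but rational over all completions. Kunyavskii \cite{Kun} gave examples among tori and surfaces. For two quadrics the obstruction is a class in a Tate--Shafarevich group, so it vanishes as soon as it vanishes over extensions of coprime degrees. Theorem~\ref{thm:main} applies to an arbitrary counterexample to the Hasse principle, including one with a zero-cycle of degree \(1\).

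Recall that \(X\) is \emph{universally \(\CH_0\)-trivial} if \(\deg\colon\CH_0(X_E)\to\Z\) is bijective for every field extension \(E\). In that case all unramified cohomology of \(X\), in particular its Brauer group, is constant \cite{Mer}.

\begin{corollary}\label{cor:Q}
There is a smooth complete intersection of quadrics over \(\Q(t)\) that has a rational point, is universally \(\CH_0\)-trivial, and is rational over \(\Q_v(t)\) for every place \(v\) of \(\Q\), but is not retract rational over \(\Q(t)\).
\end{corollary}

Our method does not remove the variable \(t\) when \(k\) is a number field, so it produces no examples over \(\Q\) itself. Over a complex function field, \(t\) can be absorbed into the constants.

\begin{corollary}\label{cor:C}
Let \(F\) be the function field of a complex variety, and let \(Z\) be a projective \(F\)-scheme with \(Z(F)=\emptyset\). There is a smooth complete intersection of quadrics \(X\) over \(F\), with \(X(F)\neq\emptyset\), that is not retract rational over \(F\) but is rational over every extension of \(F\) in which \(Z\) has a point.

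In particular, over \(\CC(s)\) there is a smooth complete intersection of quadrics that is rational at every place and universally \(\CH_0\)-trivial, but not retract rational.
\end{corollary}

For comparison, the irrational surfaces of \cite{BCTSSD} also become rational over extensions of coprime degrees, but they are stably rational.

We prove irrationality by degeneration. By the corollaries, the argument cannot go through zero-cycles, as it does in the specialization method of Voisin \cite{Voi} and Colliot-Th\'el\`ene--Pirutka \cite{CTP}. We specialize \(R\)-equivalence instead, as in work of Koll\'ar \cite{Kol04} and Madore \cite{Mad}; see also \cite{CTP}. The idea of separating \(R\)-equivalence classes with an anisotropic special fiber appears in \cite{Kol04}. Anisotropic forms with monomial coefficients are central to Schreieder's work on hypersurfaces \cite{Sch}, recently extended in \cite{Hot,BBPZ}. The main task here is to impose such anisotropy with so few quadrics that a single point of \(Z\) yields an \((r-1)\)-plane on \(X\).

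\section{Linear spaces and \(R\)-equivalence on intersections of quadrics}\label{sec:background}

This section collects a sufficient condition for rationality and one for irrationality. The lemmas are known, and we include their short proofs. All fields have characteristic \(0\).

The first lemma extends projection from a line on an intersection of two quadrics \cite[Proposition 2.2]{CTSSD}. Its linear algebra is that of \(1\)-generic matrices \cite{Eis}.

\begin{lemma}\label{lem:rational}
Let \(X\subset\P^N_F\) be a smooth complete intersection of \(r<N\) quadrics. If \(X\) contains an \((r-1)\)-plane defined over \(F\), then \(X\) is \(F\)-rational.
\end{lemma}

\begin{proof}
Choose coordinates \((x,y)\), with \(x=(x_1,\dots,x_r)\), in which the plane is \(y=0\). The equations of \(X\) then read
\[M(y)x+q(y)=0,\]
where \(M\) is an \(r\times r\) matrix of linear forms and \(q\) is a vector of quadratic forms. Since \(X\) is smooth along the plane, the linear form \(\mu^{T}M(y)x\) in \(y\) is nonzero for all nonzero \(\mu,x\in\overline F^{\,r}\).

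We claim that \(\det M\neq0\). Otherwise, let \(p<r\) be the largest rank of \(M(y)\), attained at \(y_0\). After row and column operations over \(\overline F\), we may assume \(M(y_0)=\operatorname{diag}(I_p,0)\). The leading \((p+1)\times(p+1)\) minor of \(M(y_0+\epsilon y)\) vanishes identically, and its coefficient of \(\epsilon\) is the entry \(M(y)_{p+1,p+1}\). This entry is nonzero by the previous paragraph, a contradiction.

The open subset \(\det M(y)\neq0\) of \(X\) is therefore the graph of \(x=-M(y)^{-1}q(y)\) over a dense open subset of \(\P^{N-r}\). As \(X\) is geometrically integral, it is rational.
\end{proof}

\begin{lemma}\label{lem:Bertini}
Let \(Y\subset\P^N_k\) be a smooth closed subscheme that is cut out scheme-theoretically by quadrics. If \(N\geq r+2\dim Y\), then \(Y\) lies on a smooth complete intersection of \(r\) quadrics defined over \(k\).
\end{lemma}

\begin{proof}
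By Bertini's theorem, a general \(r\)-tuple of quadrics containing \(Y\) meets transversally away from \(Y\). Let \(Y'\) be a component of \(Y\), of dimension \(\delta\). The quadrics containing \(Y\) generate the twisted conormal bundle of \(Y'\), which has rank \(N-\delta\). So the tuples whose differentials are dependent at a given point of \(Y'\) have codimension \(N-\delta-r+1>\delta\). Hence a general tuple is transversal along \(Y'\) as well. Since \(k\) is infinite, such a tuple exists over \(k\).
\end{proof}

\subsection{Isolated points of a special fiber}

Let \(Y\) be a projective scheme over a field \(K\). Then \emph{\(R\)-equivalence} on \(Y(K)\) is the equivalence relation generated by \(\varphi(0)\sim\varphi(\infty)\), for \(K\)-morphisms \(\varphi\colon\P^1_K\to Y\). We call \(\eta\in Y(K)\) \emph{\(R\)-isolated} if every such \(\varphi\) with \(\varphi(0)=\eta\) is constant. An \(R\)-isolated point is \(R\)-equivalent only to itself.

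\begin{lemma}[Koll\'ar \cite{Kol04}, Madore \cite{Mad}]\label{lem:specialization}
Let \(\mathcal Y\) be a projective scheme over \(K[[\tau]]\). The specialization map \(\mathcal Y(K((\tau)))\to\mathcal Y(K)\) sends \(R\)-equivalent points to \(R\)-equivalent points.
\end{lemma}

\begin{proof}
A morphism \(\P^1_{K((\tau))}\to\mathcal Y\) extends to a morphism \(S\to\mathcal Y\), where \(S\) is obtained from \(\P^1_{K[[\tau]]}\) by successively blowing up closed points \cite[Theorem 9.2.7]{Liu}. The points \(0\) and \(\infty\) specialize to \(K\)-points of the special fiber \(S_0\). It is therefore enough to show that all \(K\)-points of \(S_0\) are \(R\)-equivalent.

This holds before any blow-up. Suppose it holds for \(S\), and let \(S'\to S\) be the blow-up of a closed point \(p\). Every nonconstant morphism \(\P^1_K\to S_0\) lifts to \(S_0'\). If two distinct \(K\)-points of \(S'_0\) have the same image in \(S_0\), then \(p\) is a \(K\)-point and both lie on the exceptional curve, which is \(\P^1_K\). So the assertion holds for \(S'\).
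\end{proof}

A geometrically integral \(F\)-variety \(X\) is \emph{retract rational} if the identity of some dense open \(U\subset X\) factors as \(U\to U'\to U\), with \(U'\) open in an affine space over \(F\). This property is preserved by field extension, and stably rational varieties have it.

\begin{lemma}[see \cite{AM,KS}]\label{lem:retract}
If \(X\) is smooth, projective and retract rational over \(F\), then all points of \(X(F)\) are \(R\)-equivalent.
\end{lemma}

\begin{proof}
Over any extension of \(F\), two points of \(U\) are \(R\)-equivalent on \(X\): join their images in \(U'\) by a line and map this line back to \(X\). Since \(F\) is infinite, \(U'\) has an \(F\)-point, so there is a point \(x_0\in U(F)\). Now let \(x\in X(F)\). By smoothness, \(x\) is the specialization of a point of \(U(F((\tau)))\). That point is \(R\)-equivalent to \(x_0\), so \(x\sim x_0\) by Lemma~\ref{lem:specialization}.
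\end{proof}

Together, the last two lemmas give the obstruction that we will use.

\begin{corollary}\label{cor:criterion}
Let \(\mathcal X\subset\P^N_{k[t]}\) be a closed subscheme with smooth, geometrically integral generic fiber \(X\), and let \(X_0\) be its fiber at \(t=0\). Assume that \(\mathcal X\) contains \(B\times\A^1\) for a subvariety \(B\subset\P^N_k\). Let \(k\subset L\subset K\) be fields, and suppose that \(B(K)\) contains distinct points \(o\) and \(\eta\) such that \(\eta\) is \(R\)-isolated on \((X_0)_K\). Then \(X\) is not retract rational over \(L((t^{1/e}))\) for any \(e\geq1\).
\end{corollary}

\begin{proof}
Otherwise \(X\) is retract rational over \(K((t^{1/e}))\). By Lemma~\ref{lem:retract}, the constant points \(o\) and \(\eta\) are \(R\)-equivalent on \(X\) over this field. By Lemma~\ref{lem:specialization}, they are then \(R\)-equivalent on \((X_0)_K\), which is impossible because \(\eta\) is \(R\)-isolated.
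\end{proof}

\section{Construction of the examples}\label{sec:construction}

We may assume that \(Z\) is smooth, though possibly disconnected. Indeed, a projective resolution of \(Z_{\mathrm{red}}\) is an isomorphism over a dense open subset. By Noetherian induction on the complement, there is a smooth projective \(k\)-scheme \(Z'\) with a morphism to \(Z\) that is surjective on \(L\)-points for every field \(L\supset k\). We replace \(Z\) by \(Z'\).

After a Veronese embedding, \(Z\subset\P^{d-1}\) is the zero scheme of a vector of quadratic forms
\[f=(f_1,\dots,f_\rho)\colon k^d\to k^\rho.\]
Let \(\beta\colon k^d\times k^d\to k^\rho\) be the symmetric bilinear map with \(\beta(v,v)=f(v)\).

We want the special fiber to impose an equation \(\sum_\iota \lambda_\iota f(y_\iota)=0\) on many vectors \(y_\iota\), where the \(\lambda_\iota\) are distinct squarefree monomials in auxiliary coordinates. If \(Z\) has no point, a valuation argument forces all \(y_\iota\) to vanish. If \([v]\) is a point of \(Z\), the multiples \(y_\iota=\mu_\iota v\) form a linear space of solutions. However, rewriting this equation term by term as a system of quadrics takes more quadrics than there are vectors, and then the linear space is too small for Lemma~\ref{lem:rational}.

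We avoid this by sharing equations among the terms. The set system that we use is the one underlying the caching scheme of Maddah-Ali--Niesen \cite{MN}. It is an instance of a dense graph decomposed into large induced matchings, as studied in \cite{AMS}.

\subsection{Equations for the special fiber}\label{sec:special}

Put \(m=4d\), and let \(\ell>m\) be an integer. Throughout, \(U\) ranges over the \(m\)-element subsets of \(\{1,\dots,\ell\}\), and \(T\) ranges over the \((m-1)\)-element subsets. Let \(I\) be the set of pairs \((U,i)\) with \(i\in U\). Set
\[
n=\ell+\binom{\ell}{m-1},\qquad
r=(n+1)+d\binom{\ell}{m}+\rho\left(m\binom{\ell}{m-1}+1\right).
\]
Then \(|I|=m\binom{\ell}{m}\) has order \(\ell^m\), while \(r=|I|/4+O(\ell^{m-1})\). We fix \(\ell\) so large that
\begin{equation}\label{eq:count}
|I|\geq 3r+2d.
\end{equation}

By Lemma~\ref{lem:Bertini}, there is a smooth complete intersection of \(n+1\) quadrics
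\[B=\{g_0=\dots=g_n=0\}\subset\P^{2n+1}_k\]
through the point \(o=[1:0:\dots:0]\). It is geometrically integral of dimension \(n\), and its canonical bundle is trivial. Write \(u=(u_0,\dots,u_{2n+1})\) for the coordinates. In the chart \(u_0=1\), some \(n\) of the other coordinates form a system of local parameters on \(B\) at \(o\). We name these \(n\) coordinates \(a_i\), for \(1\le i\le\ell\), and \(c_T\), for each \(T\).

Let \(\P^N\) be the projective space whose coordinates are \(u\) together with the entries of the following vectors:
\begin{itemize}
\item a vector \(y_{U,i}\) of length \(d\) for each \((U,i)\in I\),
\item a vector \(z_{T,i}\) of length \(\rho\) for each \(T\) and each \(i\in T\), and
\item a vector \(z_T\) of length \(\rho\) for each \(T\).
\end{itemize}
In particular, \(N\geq|I|\). Define \(X_0\subset\P^N_k\) by
\begin{align}
g_0(u)=\dots=g_n(u)&=0,\label{eq:B}\\
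\sum_{i\in U}a_i\,y_{U,i}&=0&&\text{for each }U,\label{eq:linear}\\
u_0\,z_{T,i}-\sum_{j\notin T}\beta\bigl(y_{T\cup\{j\},i},\,y_{T\cup\{j\},j}\bigr)&=0&&\text{for each }T\text{ and }i\in T,\label{eq:zTi}\\
u_0\,z_T-\sum_{i\in T}a_i\,z_{T,i}&=0&&\text{for each }T,\label{eq:zT}\\
\sum_T c_T\,z_T&=0.\label{eq:last}
\end{align}
Counted entry by entry, these are exactly \(r\) quadratic forms, which we call \(Q_1,\dots,Q_r\). We identify \(B\) with the subvariety of \(X_0\) where all the \(y\)- and \(z\)-coordinates vanish.

\begin{lemma}\label{lem:isolated}
Let \(L/k\) be a field extension with \(Z(L)=\emptyset\), and let \(K=L(B)\). Then the generic point \(\eta\in B(K)\) is \(R\)-isolated on \((X_0)_K\).
\end{lemma}

\begin{proof}
Let \(\varphi\colon\P^1_K\to(X_0)_K\) satisfy \(\varphi(0)=\eta\). Since \(u_0(\eta)\neq0\), we can view \(\varphi\) as a solution of \eqref{eq:B}--\eqref{eq:last} over a rational function field \(K(s)\), with \(u_0=1\).

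By \eqref{eq:B}, the \(u\)-coordinates define a morphism \(\P^1_K\to B_K\) sending \(0\) to \(\eta\). If it were nonconstant, spreading it out would give a rational curve through a general point of \(B_{\overline L}\). But in characteristic \(0\), a smooth projective variety with trivial canonical bundle is not uniruled \cite[Corollary IV.1.11]{Kol96}. So the \(u\)-coordinates of \(\varphi\) are those of \(\eta\). In particular, the values of \(a_i\) and \(c_T\) are the local parameters at \(o\) themselves, viewed as elements of \(K\).

Next we eliminate the \(z\)-coordinates. Substituting \eqref{eq:zTi} into \eqref{eq:zT} and then using \eqref{eq:linear} with \(U=T\cup\{j\}\), we find
\[
z_T=\sum_{j\notin T}\beta\Bigl(\,\sum_{i\in T}a_i\,y_{T\cup\{j\},i},\ y_{T\cup\{j\},j}\Bigr)
=-\sum_{j\notin T}a_j\,f\bigl(y_{T\cup\{j\},j}\bigr).
\]
Thus \eqref{eq:last} becomes
\begin{equation}\label{eq:diagonal}
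\sum_{(U,j)\in I}a_j\,c_{U\setminus\{j\}}\,f(y_{U,j})=0.
\end{equation}

We conclude as in Springer's theorem on quadratic forms over valued fields. The elements \(a_i\), \(c_T\) and \(s\) form a regular system of parameters at the \(L\)-point \((o,0)\) of \(B_L\times\A^1\). They define a valuation \(\nu\) on \(K(s)\), trivial on \(L\), with residue field \(L\) and with value group \(\Z^{n+1}\), ordered lexicographically. The values of these parameters are the standard basis vectors. For a nonzero vector \(y\), let \(\nu(y)\) be the least valuation of an entry.

Every nonzero \(y\in K(s)^d\) satisfies
\[f(y)\neq0\quad\text{and}\quad\nu(f(y))=2\nu(y).\]
To see this, scale \(y\) so that \(\nu(y)=0\). Its reduction \(\overline y\in L^d\) is nonzero, and \(f(\overline y)\neq0\) because \(Z(L)=\emptyset\).

Consequently, if \(y_{U,j}\neq0\), then the corresponding term of \eqref{eq:diagonal} is nonzero, and its valuation is congruent to \(\nu(a_j)+\nu(c_{U\setminus\{j\}})\) modulo \(2\). These classes are distinct for distinct pairs \((U,j)\). A nonempty sum of vectors with distinct valuations is nonzero, so all \(y_{U,j}\) vanish. By \eqref{eq:zTi} and \eqref{eq:zT}, so do all the \(z\)-coordinates. Hence \(\varphi\) is constant.
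\end{proof}

\subsection{Equations for \(X\)}\label{sec:smoothing}

By \eqref{eq:count}, we can choose a subset \(I_0\subset I\) with \(r\) elements. Let \(\Sigma\subset\P^N\) be the image of the Segre embedding of \(Z\times\P^{r-1}\) that sends \(([v],[\mu_\iota]_{\iota\in I_0})\) to the point with
\[y_\iota=\mu_\iota v\quad\text{for }\iota\in I_0\]
and with all other coordinates zero. Each point of \(Z\) gives an \((r-1)\)-plane in \(\Sigma\).

The variety \(\Sigma\) lies on \(X_0\). Indeed, its \(u\)- and \(z\)-coordinates vanish, so only \eqref{eq:zTi} needs to be checked, and this holds because \(\beta(\mu v,\mu'v)=\mu\mu'f(v)=0\).

The disjoint union \(Y=B\sqcup\Sigma\) is smooth. It is cut out scheme-theoretically by the following quadrics:
\begin{itemize}
\item the products of a \(u\)-coordinate with a \(y\)-coordinate,
\item the products of an arbitrary coordinate with a \(z\)-coordinate, or with an entry of \(y_\iota\) for \(\iota\notin I_0\),
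\item the forms \(g_0(u),\dots,g_n(u)\), and
\item the \(2\times2\) minors of the matrix \((y_\iota)_{\iota\in I_0}\), and the entries of \(f(y_\iota)\) for \(\iota\in I_0\).
\end{itemize}
Since \(\dim B=n<r\) and \(\dim\Sigma\leq d+r-2\), inequality \eqref{eq:count} gives
\[r+2\dim Y\leq 3r+2d\leq|I|\leq N.\]
By Lemma~\ref{lem:Bertini}, there are quadratic forms \(Q_1',\dots,Q_r'\) over \(k\) that vanish on \(Y\) and define a smooth complete intersection. We set
\[
\mathcal X=\{Q_1+tQ_1'=\dots=Q_r+tQ_r'=0\}\subset\P^N_{k[t]},
\]
and we let \(X\) be the generic fiber. The fiber at \(t=0\) is \(X_0\), and \(\mathcal X\) contains \(Y\times\A^1\). The member at \(t=\infty\) is a smooth complete intersection. As this is an open condition, \(X\) is also a smooth complete intersection of \(r\) quadrics. It has positive dimension, so it is geometrically integral.

\subsection{Proof of Theorem~\ref{thm:main} and Corollaries~\ref{cor:Q} and~\ref{cor:C}}

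The point \(o\in B(k)\) is a \(k(t)\)-point of \(X\).

Let \(E\) be an extension of \(k(t)\) with \(Z(E)\neq\emptyset\). Then \(\Sigma_E\subset X_E\) contains an \((r-1)\)-plane defined over \(E\), and \(X_E\) is rational by Lemma~\ref{lem:rational}. This proves the last assertion of Theorem~\ref{thm:main} and shows that (a) implies (b). Lemma~\ref{lem:rational} also shows that (b) implies (c), and (c) clearly implies (d).

Finally, suppose that \(Z(L)=\emptyset\), and let \(K=L(B)\). The generic point \(\eta\in B(K)\) differs from \(o\), and it is \(R\)-isolated on \((X_0)_K\) by Lemma~\ref{lem:isolated}. By Corollary~\ref{cor:criterion}, condition (d) fails. This proves Theorem~\ref{thm:main}.

\smallskip
For Corollary~\ref{cor:Q}, take \(k=\Q\) and the familiar counterexample to the Hasse principle
\[Z=\Spec\Q[x]/\bigl((x^2+x+1)(x^3-19)\bigr).\]
It has no \(\Q\)-point. The quadratic factor has a root in \(\Q_p\) for \(p\equiv1\pmod 3\). The cubic factor has a root in \(\mathbb R\), in \(\Q_p\) for \(p\equiv2\pmod3\), and in \(\Q_3\) because \(19\equiv1\pmod9\). So the variety \(X\) of Theorem~\ref{thm:main} is rational over every \(\Q_v(t)\) and is not retract rational over \(\Q(t)\).

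Now let \(E\) be any extension of \(\Q(t)\). Then \(X\) is rational over each field factor of \(E[x]/(x^2+x+1)\) and of \(E[x]/(x^3-19)\). On a smooth projective rational variety, every zero-cycle of degree \(0\) is rationally equivalent to zero. By pullback and pushforward, the kernel of \(\deg\colon\CH_0(X_E)\to\Z\) is killed by both \(2\) and \(3\), so it vanishes. The degree map is surjective because \(X\) has a rational point. This proves Corollary~\ref{cor:Q}.

\smallskip
For Corollary~\ref{cor:C}, write \(F=\CC(S)\). Choose a countable algebraically closed subfield \(k_0\subset\CC\) such that \(S\) descends to a \(k_0\)-variety \(S_0\) and \(Z\) descends to a projective scheme \(Z_0\) over \(k=k_0(S_0)\). Then \(Z_0(k)=\emptyset\).

The field of Puiseux series \(\bigcup_e k_0((t^{1/e}))\) is algebraically closed and has the cardinality of the continuum, so it is isomorphic to \(\CC\) over \(k_0\). Also, \(k\) and \(k_0((t^{1/e}))\) are linearly disjoint over \(k_0\) inside \(k((t^{1/e}))\). We therefore obtain inclusions
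\[k(t)\subset F\subset\bigcup_{e\geq1}k((t^{1/e})).\]
Let \(X\) be the variety given by Theorem~\ref{thm:main} for \(Z_0\). A retraction involves only finitely many coefficients. So if \(X_F\) were retract rational, then \(X\) would be retract rational over some \(k((t^{1/e}))\), contradicting \(Z_0(k)=\emptyset\). The other required properties of \(X_F\) are part of Theorem~\ref{thm:main}.

For the last assertion, take \(F=\CC(s)\) and
\[Z=\Spec F[x]/\bigl((x^3-3x-s)(x^2-s^2+4)\bigr).\]
The cubic has Galois group \(S_3\), and the quadratic defines its discriminant field, so \(Z(F)=\emptyset\). At each place of \(F/\CC\) the decomposition group is cyclic. Hence it fixes a root of the cubic or lies in \(A_3\), and in both cases \(Z\) has a point over the completion. Thus \(X_F\) is rational at every place. Since \(Z\) has points of degrees \(2\) and \(3\), universal \(\CH_0\)-triviality follows as above.
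\qed

\begin{remark}\label{rem:converse}
Let \(Z\) be any scheme of finite type over \(k\). We claim that there is a smooth projective \(X\) over \(k(t)\) for which (a) and (c) are equivalent for all \(L\) if and only if
\begin{equation}\label{eq:closed}
Z\bigl(L((s))\bigr)\neq\emptyset\ \Longrightarrow\ Z(L)\neq\emptyset\qquad\text{for all }L/k.
\end{equation}

Suppose that \(X\) exists and that \(Z(L((s)))\neq\emptyset\). Then \(X\) is rational over \(L((s))(t)\), and hence over \(L(t)((s))\). By Kontsevich--Tschinkel \cite{KT}, rationality specializes in smooth proper families in equal characteristic \(0\). So \(X\) is rational over \(L(t)\), and \(Z(L)\neq\emptyset\).

Conversely, assume \eqref{eq:closed}. Partition \(Z_{\mathrm{red}}\) into smooth affine varieties, and let \(Z'\) be the disjoint union of smooth projective compactifications of these. An \(L\)-point of \(Z\) gives an \(L\)-point of \(Z'\), which in turn gives an \(L((s))\)-point of \(Z\). Thus \(Z\) and \(Z'\) have points over the same fields, and Theorem~\ref{thm:main} applied to \(Z'\) provides \(X\).
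\end{remark}

\begin{thebibliography}{BCTSSD85}

\bibitem[AMS13]{AMS} N. Alon, A. Moitra, and B. Sudakov, \emph{Nearly complete graphs decomposable into large induced matchings and their applications}, J. Eur. Math. Soc. \textbf{15} (2013).

\bibitem[AM11]{AM} A. Asok and F. Morel, \emph{Smooth varieties up to \(\mathbb A^1\)-homotopy and algebraic \(h\)-cobordisms}, Adv. Math. \textbf{227} (2011).

\bibitem[BCTSSD85]{BCTSSD} A. Beauville, J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, and P. Swinnerton-Dyer, \emph{Vari\'et\'es stablement rationnelles non rationnelles}, Ann. of Math. (2) \textbf{121} (1985).

\bibitem[BW23]{BW} O. Benoist and O. Wittenberg, \emph{Intermediate Jacobians and rationality over arbitrary fields}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{56} (2023).

\bibitem[BBPZ26]{BBPZ} C. B\"ohning, H.-C. Graf von Bothmer, A. Pirutka, and Z. Zhang, \emph{Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.

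\bibitem[CTP16]{CTP} J.-L. Colliot-Th\'el\`ene and A. Pirutka, \emph{Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{49} (2016).

\bibitem[CTSSD87]{CTSSD} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, and P. Swinnerton-Dyer, \emph{Intersections of two quadrics and Ch\^atelet surfaces. I}, J. Reine Angew. Math. \textbf{373} (1987).

\bibitem[Eis88]{Eis} D. Eisenbud, \emph{Linear sections of determinantal varieties}, Amer. J. Math. \textbf{110} (1988).

\bibitem[FJ24]{FJ} S. Frei and L. Ji, \emph{A threefold violating a local-to-global principle for rationality}, Res. Number Theory \textbf{10} (2024).

\bibitem[HT21]{HT} B. Hassett and Yu. Tschinkel, \emph{Rationality of complete intersections of two quadrics over nonclosed fields}, Enseign. Math. \textbf{67} (2021).

\bibitem[Hot26]{Hot} J. Hotchkiss, \emph{The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.

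\bibitem[KS15]{KS} B. Kahn and R. Sujatha, \emph{Birational geometry and localisation of categories}, Doc. Math., Extra Vol. Merkurjev (2015).

\bibitem[Kol96]{Kol96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Kol04]{Kol04} J. Koll\'ar, \emph{Specialization of zero cycles}, Publ. Res. Inst. Math. Sci. \textbf{40} (2004).

\bibitem[KT19]{KT} M. Kontsevich and Yu. Tschinkel, \emph{Specialization of birational types}, Invent. Math. \textbf{217} (2019).

\bibitem[Kun24]{Kun} B. Kunyavskii, \emph{Tori and surfaces violating a local-to-global principle for rationality}, C. R. Math. Acad. Sci. Paris \textbf{362} (2024).

\bibitem[KP23]{KP} A. Kuznetsov and Yu. Prokhorov, \emph{Rationality of Fano threefolds over non-closed fields}, Amer. J. Math. \textbf{145} (2023).

\bibitem[Liu02]{Liu} Q. Liu, \emph{Algebraic geometry and arithmetic curves}, Oxford University Press, 2002.

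\bibitem[MN14]{MN} M. A. Maddah-Ali and U. Niesen, \emph{Fundamental limits of caching}, IEEE Trans. Inform. Theory \textbf{60} (2014).

\bibitem[Mad05]{Mad} D. Madore, \emph{Hypersurfaces cubiques: \'equivalence rationnelle, \(R\)-\'equivalence et approximation faible}, thesis, Universit\'e Paris-Sud, 2005.

\bibitem[Mer08]{Mer} A. Merkurjev, \emph{Unramified elements in cycle modules}, J. Lond. Math. Soc. (2) \textbf{78} (2008).

\bibitem[Sch19]{Sch} S. Schreieder, \emph{Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. \textbf{32} (2019).

\bibitem[Voi15]{Voi} C. Voisin, \emph{Unirational threefolds with no universal codimension 2 cycle}, Invent. Math. \textbf{201} (2015).

\bibitem[Wan18]{Wang} X. Wang, \emph{Maximal linear spaces contained in the base loci of pencils of quadrics}, Algebr. Geom. \textbf{5} (2018).

\end{thebibliography}

\end{document}
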